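\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\E{{\mathbb E}}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\HH{{\mathbb H}}
\def\EE{{\mathcal E}}
\def\P{{\mathcal P}}
\def\F{{\mathcal F}}
\def\G{{\mathcal G}}
\def\C{{\mathcal C}}
\def\X{{\mathcal X}}
\def\RR{{\mathcal R}}
\def\eps{\varepsilon}
\def\emp{\widehat\mu^n}
\def\wemp{\widetilde\mu^n}

\title{Strong propagation of chaos for closed-loop Nash equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that all approximate closed-loop Nash equilibria of a large monotone stochastic differential game propagate chaos in total variation, without using the master equation. Costs may be path-dependent and merely measurable in the state, actions may be unbounded, and common noise is allowed. Under a Lipschitz condition in the measure variable, the relative entropy of an entire $n$-player $\eps$-Nash equilibrium with respect to the mean field model is $O(1+n\eps)$, which is the optimal order. The estimates cover local couplings as soon as each player has a diverging number of neighbors, and vanishing noise $\sigma_n$ as soon as $\sigma_n^2\log n\to\infty$. We show that the second threshold is sharp, and that uniqueness of the mean field equilibrium cannot replace monotonicity.
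\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the convergence problem of mean field game theory. In its simplest form, $n$ players steer the diffusions $dX^i_t=\alpha^i_t\,dt+dW^i_t$. Player $i$ chooses $\alpha^i$ as a function of the past of all $n$ states, in order to minimize
\[
\E\left[\int_0^T L(t,X^i,\alpha^i_t)\,dt+G(X^i,\emp)\right],\qquad \emp=\frac1n\sum_{j=1}^n\delta_{X^j}.
\]
The theory of \cite{lasry-lions,HMC} predicts that, for large $n$, a Nash equilibrium resembles $n$ independent copies of one optimally controlled diffusion, whose law $\mu$ solves a fixed point problem.

Our starting point is the note \cite{lacker-strong}. There Girsanov's theorem is used to show that McKean-Vlasov particle systems with measurable drifts propagate chaos in total variation, and the irregular feedback controls of mean field games are given as a motivation. That result applies when each drift is a prescribed function of one particle and of the empirical measure. A Nash equilibrium has no such form a priori. It is defined only by an inequality, and the whole population may react to a single player. We prove the same strong conclusion for the equilibria themselves. Under the Lasry-Lions monotonicity condition and a Lipschitz condition in the measure variable, the law $P$ of \emph{any} closed-loop $\eps$-Nash equilibrium satisfies
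\begin{equation}\label{headline}
H(P\,|\,\mu^{\otimes n})\le C(1+n\eps).
\end{equation}
For $\eps=O(1/n)$, a typical group of $k$ players is therefore within $O(\sqrt{k/n})$ of $\mu^{\otimes k}$ in total variation on path space.

There are two established approaches to closed-loop convergence. The first, due to Cardaliaguet, Delarue, Lasry, and Lions \cite{CDLL}, uses a smooth solution of the master equation. It gives rates, and it underlies the central limit theorem of \cite{DLR} and the sharp local estimates of \cite{arnese-lacker}. Rates have also been obtained from less regular solutions of the master equation \cite{mou-zhang}, from backward SDEs under smallness or dissipativity conditions \cite{possamai-tangpi}, and from derivative estimates on the Nash system \cite{CJR}. These works study equilibria described by a system of equations, and they need regular data or small couplings. The second approach, due to Lacker \cite{lacker-closed} and extended in \cite{lacker-leflem,djete}, is by compactness. It treats all approximate equilibria and needs no monotonicity. However, it assumes continuous data and compact action sets, and it gives weak convergence without a rate. To our knowledge, \eqref{headline} is the first quantitative convergence theorem for arbitrary approximate closed-loop equilibria of monotone games.

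The constants are explicit, which lets us treat two singular limits. For \emph{local couplings}, where players interact within a distance $r_n\to0$, Cardaliaguet \cite{cardaliaguet-local} proved convergence when $r_n$ decays like a power of $1/\log n$. We prove it in the whole range $nr_n^d\to\infty$. For \emph{vanishing noise} of size $\sigma_n$, we show that the mean field description holds when $\sigma_n^2\log n\to\infty$, and that it can fail whenever $\sigma_n^2\log n$ is bounded. We also give a game whose mean field equilibrium is unique, and yet is not the limit of a certain sequence of approximate Nash equilibria.

The proofs are probabilistic and short. Their main object is the empirical measure in which each player is weighted by the likelihood ratio of that player's own deviation. This object comes from \cite{lacker-closed}, and the principle that few players can be pivotal in a noisy environment goes back at least to \cite{FLP}. What is new is to use it at fixed $n$, together with the monotonicity argument of \cite{lasry-lions}, so that it closes an inequality for the relative entropy. Unbounded actions are handled by a second device, a deviation carried out only with small probability. We do not address the selection of an equilibrium in non-monotone games, nor dynamics that depend on the measure.

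Section \ref{se:results} contains the statements. Section \ref{se:existence} treats the mean field game, Section \ref{se:main} proves the convergence theorems, and Section \ref{se:sharp} constructs the counterexamples.

\section{Main results}\label{se:results}

\subsection{Notation and topologies}
Fix $T>0$, a dimension $d$, and a Polish space $E$ of initial states. Let $\C$ be the space of continuous paths $[0,T]\to\R^d$ started at the origin, and set $\X=E\times\C$. The set $\P(\X)$ of probability measures carries the Borel $\sigma$-field of weak convergence. We write $\langle\nu,\varphi\rangle=\int\varphi\,d\nu$ and $\|\nu\|_{\mathrm{TV}}=\sup_{|\varphi|\le1}\langle\nu,\varphi\rangle$. Relative entropy is denoted by $H$, so Pinsker's inequality reads $\|\nu-\nu'\|^2_{\mathrm{TV}}\le2H(\nu|\nu')$. The $\tau$-topology on $\P(\X)$ is generated by the maps $\nu\mapsto\langle\nu,\varphi\rangle$ with $\varphi$ bounded and measurable. For a continuous local martingale $M$, let $\EE_t(M)=\exp(M_t-\frac12[M]_t)$.

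\subsection{The game and its mean field model}
Let $B^0$ and $X^i=(\xi^i,B^i)$, $1\le i\le n$, be the coordinates on $\C\times\X^n$. Under the reference measure $P_0$, the variables $\xi^1,\dots,\xi^n,B^0,\dots,B^n$ are independent, each $B^i$ is a Wiener process, and $\xi^i$ has law $\lambda_i$. The $\lambda_i$ are arbitrary and may be point masses. Let $(\F_t)$ be the augmented natural filtration.

A \emph{strategy} is a bounded progressive process with values in a set $A\subset\R^d$. The bound may depend on the strategy. A profile $\alpha=(\alpha^1,\dots,\alpha^n)$ of strategies determines the measure
\[
P^\alpha=\EE_T\Big(\sum_{i=1}^n\int_0^\cdot\alpha^i_t\cdot dB^i_t\Big)P_0 .
\]
Under $P^\alpha$, the processes $W^i=B^i-\int_0^\cdot\alpha^i_t\,dt$ and the common noise $B^0$ are independent Wiener processes. The cost of player $i$ is
\[
J_i(\alpha)=\E^\alpha\left[\int_0^TL(t,X^i,\alpha^i_t)\,dt+G(X^i,\emp)\right].
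\]
A profile is an \emph{$\eps$-Nash equilibrium} if no player $i$ can lower $J_i$ by more than $\eps$ by changing $\alpha^i$ alone. The other strategies are then kept fixed as functions of the paths. This is the closed-loop notion of \cite{lacker-closed}.

All data may depend measurably on $B^0$, with constants that do not, and we suppress this dependence. Since costs will only be measurable, the physical state $Y^i$ of a player can be any measurable functional of $(X^i,B^0)$. For example, it can be the solution of $dY^i_t=\sigma(t,Y^i)dB^i_t+\sigma_0dB^0_t$ whenever this equation is strongly solvable, or such a process stopped on leaving a domain, as in \cite{campi-fischer}.

We use the following assumptions.
\begin{itemize}
\item[(A)] The set $A$ is nonempty, closed, and convex. The function $L(t,x,a)$ is progressive in $(t,x,B^0)$, continuous in $a$, and bounded when $a$ is bounded. For some $c>0$, the map $a\mapsto L(t,x,a)-\frac c2|a|^2$ is convex. The function $G:\X\times\P(\X)\to\R$ is measurable, with $|G|\le\Lambda$.
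\item[(M)] For all $\nu,\nu'\in\P(\X)$, we have $\langle\nu-\nu',G(\cdot,\nu)-G(\cdot,\nu')\rangle\ge0$.
\end{itemize}
In the next three, $\HH$ is a separable Hilbert space with inner product $(\cdot,\cdot)$, the maps $G_0:\X\to\R$, $\phi:\X\to\HH$, and $\Gamma:\P(\X)\to\HH$ are measurable, $\|\phi\|\le1$, and
\[
\big|G(x,\nu)-G_0(x)-(\phi(x),\Gamma(\nu))\big|\le\delta\quad\text{for all }(x,\nu).
\]
\begin{itemize}
\item[(B1)] $\|\Gamma(\nu)-\Gamma(\nu')\|\le R$ for all $\nu,\nu'$.
\item[(B2)] $\delta=0$, and $\|\Gamma(\nu)-\Gamma(\nu')\|\le\ell\,\|\langle\nu-\nu',\phi\rangle\|$ for all $\nu,\nu'$.
\item[(B3)] $\delta=0$, and $\|\Gamma(\nu)-\Gamma(\nu')\|^2\le\ell\,\langle\nu-\nu',G(\cdot,\nu)-G(\cdot,\nu')\rangle$ for all $\nu,\nu'$.
\end{itemize}
Note that (B3) implies (B2), which implies (B1) with $R=2\ell$. Examples are given in Section \ref{se:examples}.

The mean field model lives on the space above with a single player $X=(\xi,B)$, whose initial law is $\lambda_0=\frac1n\sum_{i=1}^n\lambda_i$. For a strategy $a$ on this space, let $\mu^a$ be the conditional law of $X$ given $B^0$ under $P^a$.

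\begin{definition}
A one-player strategy $\bar\alpha$ is a \emph{mean field equilibrium} if, with $\mu=\mu^{\bar\alpha}$, it minimizes $\E^a[\int_0^TL(t,X,a_t)\,dt+G(X,\mu)]$ over all one-player strategies $a$.
\end{definition}

\begin{theorem}\label{th:existence}
Under (A) and (M), there is at most one mean field equilibrium. One exists if, in addition, $A$ is bounded and $G(x,\cdot)$ is continuous along line segments.
\end{theorem}

This auxiliary result is close to known ones, such as those of \cite{carmona-lacker} without common noise. When $A$ is unbounded, existence of a (bounded) equilibrium $\bar\alpha$ will be a hypothesis.

\subsection{Propagation of chaos}
Let $\bar\alpha$ be the mean field equilibrium, $\mu=\mu^{\bar\alpha}$, and let $V(\xi)$ be its expected cost given the initial state. Set $V_i=\langle\lambda_i,V\rangle$. Write $\bar\alpha^i$ for $\bar\alpha$ evaluated along $(X^i,B^0)$, and let $Q$ be the law of the profile $(\bar\alpha^1,\dots,\bar\alpha^n)$. Under $Q$ the players are independent given $B^0$. If the $\lambda_i$ are equal, their conditional law is $\mu^{\otimes n}$.

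Given a profile $\alpha$, write $P=P^\alpha$ and $\E=\E^\alpha$. We measure how far the players are from solving the mean field control problem by
\[
\RR=\frac1n\sum_{i=1}^n\left(\E\left[\int_0^TL(t,X^i,\alpha^i_t)\,dt+G(X^i,\mu)\right]-V_i\right).
\]
For $I\subset\{1,\dots,n\}$, let $P_I$ and $Q_I$ be the laws of $(B^0,(X^i)_{i\in I})$ under $P$ and $Q$. Finally, let $(K,K')$ be either of the pairs
\begin{equation}\label{constants}
K=K'=e^{1+16\Lambda/c},\qquad\text{or, if $A$ has diameter $D<\infty$,}\qquad K=e^{D^2T},\quad K'=1.
\end{equation}

\begin{theorem}\label{th:main}
Assume (A) and (M), and suppose a mean field equilibrium exists. Let $\alpha$ be any $\eps$-Nash equilibrium. Then, for $1\le k\le n$,
\begin{equation}\label{chaos}
\binom nk^{-1}\sum_{|I|=k}\|P_I-Q_I\|^2_{\mathrm{TV}}\le\frac{2k}nH(P|Q)\le\frac{2k}c\RR .
\end{equation}
Moreover, the following hold:
\begin{enumerate}
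\item Under (B1), $\RR\le K'\eps+4\delta+R\sqrt{K/n}$.
\item Under (B2),
\[
H(P|Q)\le1+\frac{8K\ell^2}{c^2}+\frac{2K'}c\,n\eps,\qquad\frac1n\sum_{i=1}^n|J_i(\alpha)-V_i|\le C\big(\eps+\sqrt\eps+n^{-1/2}\big),
\]
where $C$ depends only on $(K,K',\ell,c)$.
\item Under (B3), $\RR\le K'\eps+K\ell/(4n)$.
\end{enumerate}
\end{theorem}

If one does not ask for a rate, continuity in the topology of \cite{lacker-strong} is enough.

\begin{theorem}\label{th:tau}
Assume (A) and (M), and suppose a mean field equilibrium exists. Suppose that the data do not depend on $B^0$ or $n$, that $\lambda_i=\lambda_0$ for all $i$, and that $\nu\mapsto G(\cdot,\nu)$ is continuous from the $\tau$-topology to the supremum norm. Then, along any sequence of $\eps_n$-Nash equilibria with $\eps_n\to0$, we have $\RR\to0$. In particular, the left side of \eqref{chaos} vanishes for each fixed $k$. Also, $P(\emp\notin U)\to0$ for every measurable $\tau$-neighborhood $U$ of $\mu$.
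\end{theorem}

\begin{remark}
The entropy bound in (2) has the optimal order. The term $n\eps$ is needed even without interaction, since with a quadratic cost every player may add a drift of size $\sqrt\eps$. The constant term cannot be replaced by $o(1)$, because in smooth games the fluctuations of $\emp$ generally differ from those of independent players \cite{DLR}. If $P$ is exchangeable, the average over $I$ in \eqref{chaos} can of course be dropped.
\end{remark}

\begin{remark}
In a Markovian game, take $\lambda_i=\delta_{x_i}$. If the Nash system of \cite{CDLL} has a solution $(v^{n,i})$ with bounded feedbacks, these form a $0$-Nash equilibrium with $J_i=v^{n,i}(0,x_1,\dots,x_n)$. Then (2) gives convergence of the value functions at rate $n^{-1/2}$, on average over $i$ and uniformly in the initial configuration. For smooth data, \cite{CDLL} has the better rate $1/n$ for these values.
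\end{remark}

\subsection{Examples and local interactions}\label{se:examples}
A simple instance of (M) and (B3) is $G(x,\nu)=G_0(x)+\psi(x)g(\langle\nu,\psi\rangle)$, where $g$ is nondecreasing and Lipschitz and $\psi$ is bounded and measurable. For instance, $\psi$ may be the indicator that the player has been absorbed.

Next let $Y_t=\xi+B_t+\sigma_0B^0_t$ take values in the torus $\T^d$, write $\nu_t$ for the law of $Y_t$ under $\nu$, and let
\[
G(x,\nu)=\int_0^TF(t,Y_t,\nu_t)\,dt+F(T,Y_T,\nu_T).
\]
If $m\mapsto F(t,\cdot,m)$ is uniformly Lipschitz from $H^{-s}$ to $H^s$ for some $s>d/2$, then (B2) holds, with $\phi$ a multiple of $(\delta_{Y_t})_t$ and $\HH=L^2(dt+\delta_T;H^{-s})$.

Suppose instead that $F$ is only bounded and uniformly Lipschitz in the state, and that $d\ge3$. Convolve $F$ with a probability density whose first moment is $O(r)$ and whose Fourier coefficients vanish for $|k|>1/r$. Take for $\phi$ the normalized family $((1+|k|^2)^{-1/2}e^{2\pi ik\cdot Y_t})_{|k|\le1/r,\,t\le T}$. Then (B1) holds with $\delta=O(r)$ and $R=O(r^{1-d/2})$. The choice $r=n^{-1/d}$ in Theorem \ref{th:main}(1) gives $\RR=O(\eps+n^{-1/d})$. This bound uses no continuity in the measure at all.

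We now turn to local couplings. Let $\sigma_0=0$, let $\lambda_i=\lambda_0$, and let $A$ be bounded, with $A$ and $L$ as in (A) and $L$ independent of $B^0$. Let $g$ be bounded and measurable. Let $f:\T^d\times[0,\infty)\to\R$ be continuous, and nondecreasing and $\ell_0$-Lipschitz in its second argument. Fix a bounded, even, compactly supported probability density $\theta$, and put $\theta_r=r^{-d}\theta(\cdot/r)$ for small $r$. As in \cite{cardaliaguet-local}, the $n$ players interact through
\[
F_r(y,m)=\int_{\T^d}\theta_r(y-z)f\big(z,\theta_r*m(z)\big)\,dz,\qquad G_r(x,\nu)=g(Y_T)+\int_0^TF_r(Y_t,\nu_t)\,dt .
\]
A solution of the local mean field game is a strategy $\bar\alpha$ under which $Y_t$ has a density $\rho(t,\cdot)$, and which is optimal when $G(\cdot,\mu)$ is replaced by
\[
\bar G(x)=g(Y_T)+\int_0^Tf(Y_t,\rho(t,Y_t))\,dt .
\]

\begin{theorem}\label{th:local}
Suppose the local game has a solution with $\rho$ continuous on $[0,T]\times\T^d$, and define $Q$ from it. Let $\omega(r)=\sup_{t,y}|F_r(y,\rho(t,\cdot))-f(y,\rho(t,y))|$, which vanishes as $r\to0$. There is a constant $C$, independent of $n$, $r$, and $\eps$, such that every $\eps$-Nash equilibrium of the game with coupling $G_r$ satisfies
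\[
\frac1nH(P|Q)\le C\Big(\eps+\omega(r)+\frac1{nr^d}\Big).
\]
In particular, chaos propagates in total variation whenever $\eps_n\to0$, $r_n\to0$, and $nr_n^d\to\infty$.
\end{theorem}

If $nr_n^d$ stays bounded, then $\theta_{r_n}*\emp_t$ fails to approximate the density even for independent players. Excluding each player from the empirical measure in that player's own cost changes $\eps$ by $O(1/(nr^d))$, so the theorem covers that convention too.

\subsection{Vanishing noise and the role of monotonicity}
Let $Y^i=\xi^i+\sigma_nB^i$, so that the velocity of player $i$ is $\sigma_n\alpha^i$. By a \emph{small noise game} we mean a game of the following kind. Velocities lie in a fixed compact convex set, and the running cost is $\frac12|\sigma_n\alpha^i_t|^2$. The coupling $G$ is a fixed bounded functional of the path $Y$ and of its law, and it satisfies (M) and (B2). For each $n$, we define $\RR$ from the mean field equilibrium with noise $\sigma_n$, which exists by Theorem \ref{th:existence}.

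\begin{theorem}\label{th:noise}
\begin{enumerate}
\item If $\sigma_n^2\log n\to\infty$, then in every small noise game $\RR\to0$ along every sequence of $\eps_n$-Nash equilibria with $\eps_n\to0$.
\item For each $C>0$ there is a small noise game, with $d=1$ and a smooth terminal cost, which has the following property. Whenever $\sigma_n^2\log n\le C$, there are $O(1/n)$-Nash equilibria with $\liminf\RR>0$. Along them $Y^i_T\to0$ in probability, whereas this fails under the mean field equilibria.
\end{enumerate}
\end{theorem}

Part (2) uses trigger strategies, as does the ergodic example of \cite{cardaliaguet-rainer}. The scale $\log n$ is the one at which a single deviation becomes distinguishable from the largest of $n$ random fluctuations.

\begin{theorem}\label{th:sunspot}
There is a game satisfying (A) and (B2) whose mean field equilibrium $\mu$ is unique, together with $\eps_n$-Nash equilibria, $\eps_n\to0$, along which $\emp$ does not converge to $\mu$.
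\end{theorem}

The limit in this example is a weak equilibrium in the sense of \cite{lacker-closed}, where it is shown that such limits need not be mixtures of ordinary equilibria. The point here is that they occur even when the ordinary equilibrium is unique.

\section{Existence and uniqueness proofs}\label{se:existence}

We begin with a version of the martingale optimality principle.

\begin{lemma}\label{le:verification}
Assume (A), and let $\bar\alpha$ be a mean field equilibrium. There is a progressive process $Z$ on the one-player space such that
\[
e_t(a):=L(t,X,a)-L(t,X,\bar\alpha_t)+Z_t\cdot(a-\bar\alpha_t)\ge\frac c2|a-\bar\alpha_t|^2\quad\text{for all }a\in A,
\]
almost everywhere. If $e^i$ denotes $e$ evaluated along $(X^i,B^0)$, then every $n$-player profile $\beta$ satisfies
\begin{equation}\label{verification}
\E^\beta\left[\int_0^TL(t,X^i,\beta^i_t)\,dt+G(X^i,\mu)\right]=V_i+\E^\beta\int_0^Te^i_t(\beta^i_t)\,dt .
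\end{equation}
\end{lemma}

\begin{proof}
Let $\bar W=B-\int_0^\cdot\bar\alpha_t\,dt$. The martingale representation property is preserved by Girsanov's theorem, so
\[
\int_0^TL(t,X,\bar\alpha_t)\,dt+G(X,\mu)=V(\xi)+\int_0^TZ_t\cdot d\bar W_t+\int_0^TZ^0_t\cdot dB^0_t .
\]
The left side is bounded, so $\int_0^T(|Z|^2+|Z^0|^2)\,dt$ has all moments under $P^{\bar\alpha}$. Strategies are bounded and $\lambda_i\le n\lambda_0$. Hence the law of $(X^i,B^0)$ under $P^\beta$ has a square-integrable density with respect to $P^{\bar\alpha}$, and both the identity and the moment bounds carry over to player $i$. Under $P^\beta$ we have $d\bar W^i=dW^i+(\beta^i-\bar\alpha^i)\,dt$ with $W^i$ a Wiener process. Taking expectations gives \eqref{verification}.

The same formula holds on the one-player space. Fix $a\in A$ and apply it to the strategy which equals $a$ where $e_t(a)<0$ and equals $\bar\alpha_t$ elsewhere. Optimality of $\bar\alpha$ forces $e_t(a)\ge0$ almost everywhere. By continuity, this holds for all $a\in A$ at once. Thus $e_t$ is a $c$-convex function with minimum value $0$ at $\bar\alpha_t$, and the quadratic lower bound follows.
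\end{proof}

\subsection*{Proof of Theorem \ref{th:existence}}
Let $a$ and $a'$ be equilibria. Apply Lemma \ref{le:verification} to each of them, with the other as competitor, and add the results. The running costs cancel, leaving
\[
\frac c2\big(\E^a+\E^{a'}\big)\int_0^T|a_t-a'_t|^2dt\le-\E^{P_0}\big\langle\mu^a-\mu^{a'},G(\cdot,\mu^a)-G(\cdot,\mu^{a'})\big\rangle\le0 .
\]
This proves uniqueness.

For existence, let $z^a_t=\EE_t(\int_0^\cdot a\cdot dB)$. Let $\mathcal K$ be the set of all $z^a_T$, which is bounded in $L^2(P_0)$, and define $\mathcal L(z^a_T)=\E^{P_0}\int_0^Tz^a_tL(t,X,a_t)\,dt$. For $p\in(0,1)$, It\^o's formula gives $pz^a+(1-p)z^{a'}=z^{a''}$, where $a''=wa+(1-w)a'$ and $w=pz^a/z^{a''}$. Hence $\mathcal K$ and $\mathcal L$ are convex.

Suppose $z^{a_k}_T\to z_T$ in $L^2$, and let $z_t=\E^{P_0}[z_T|\F_t]$. Then $z^{a_k}$ and $z^{a_k}a_k$ converge in $L^2(dt\otimes P_0)$. Also $z_T>0$ by Fatou's lemma, since $\E^{P_0}\log z^{a_k}_T$ is bounded below. So $a_k$ converges in measure to a strategy $a$, with $z=z^a$ and $\mathcal L(z^{a_k}_T)\to\mathcal L(z_T)$. Thus $\mathcal K$ is closed and $\mathcal L$ is continuous.

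The map $\mathsf G(z^a_T)=G(X,\mu^a)\in L^2(P_0)$ is monotone by (M), and it is continuous along segments by bounded convergence. The theorem of Browder, Hartman, and Stampacchia \cite{browder,hartman-stampacchia} states that, for such $(\mathcal K,\mathcal L,\mathsf G)$, some $z\in\mathcal K$ satisfies
\[
\mathcal L(z')-\mathcal L(z)+\E^{P_0}[(z'-z)\mathsf G(z)]\ge0\quad\text{for all }z'\in\mathcal K .
\]
This is exactly the equilibrium condition. \hfill\qedsymbol

\section{Proofs of Theorems \ref{th:main}, \ref{th:tau}, and \ref{th:local}}\label{se:main}

Fix an $\eps$-Nash equilibrium $\alpha$, with law $P$ and Wiener processes $W^i$. Set
\[
\gamma^i=\bar\alpha^i-\alpha^i,\qquad\zeta^i_t=\EE_t\Big(\int_0^\cdot\gamma^i\cdot dW^i\Big),\qquad\Delta(x)=G(x,\emp)-G(x,\mu).
\]
Then $P^i=\zeta^i_TP$ is the law of the game when player $i$ alone switches to $\bar\alpha^i$. It accounts for every reaction of the other players. By \eqref{verification}, every profile $\beta$ satisfies
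\begin{equation}\label{cost}
J_i(\beta)=V_i+\E^\beta\int_0^Te^i_t(\beta^i_t)\,dt+\E^\beta\Delta(X^i).
\end{equation}
Put $b_i=\E\int_0^Te^i_t(\alpha^i_t)\,dt\ge0$. Girsanov's theorem and Lemma \ref{le:verification} give
\begin{equation}\label{entropy}
\RR=\frac1n\sum_{i=1}^nb_i\ge\frac c{2n}\sum_{i=1}^n\E\int_0^T|\gamma^i_t|^2dt=\frac cnH(P|Q).
\end{equation}
All three theorems follow from the next proposition.

\begin{proposition}\label{pr:key}
Assume (A). There is a random nonnegative measure $\wemp$ on $\X$, with $\E\langle\wemp,1\rangle=1$, such that
\begin{equation}\label{key}
\RR+\E\langle\emp-\mu,\Delta\rangle\le K'\eps+\E\langle\wemp-\mu,\Delta\rangle .
\end{equation}
Moreover, for every measurable function $\varphi$ of $(x,B^0)$ with values in the unit ball of a separable Hilbert space,
\begin{equation}\label{variance}
\E\|\langle\wemp-\mu,\varphi\rangle\|^2\le K/n .
\end{equation}
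\end{proposition}

\begin{proof}
\emph{Step 1: the weighted empirical measure.} Let $\G_t=\F_t\vee\sigma(B^0)$. Under $P_0$, the $B^i$ with $i\ge1$ are Wiener processes in this larger filtration, and all our Girsanov densities are martingales in it. Hence the $W^i$ are $(\G_t)$-Wiener processes under $P$, and $P=P_0$ on $\G_0$.

For the first pair of constants in \eqref{constants}, let $S_i=T\wedge\inf\{t:\zeta^i_t=K\}$. For the second, let $S_i=T$. In both cases
\begin{equation}\label{secondmoment}
\E[(\zeta^i_{S_i})^2]\le K .
\end{equation}
Indeed, in the first case $\zeta^i_{S_i}\le K$ and $\zeta^i_{S_i}$ has mean one, and in the second case $|\gamma^i|\le D$. Let $\kappa^i$ be a regular conditional law of $X^i$ given $\G_{S_i}$ under $P^i$. Note that $\kappa^i=\delta_{X^i}$ on $\{S_i=T\}$. Define
\[
\eta^i=\zeta^i_{S_i}\kappa^i,\qquad\wemp=\frac1n\sum_{i=1}^n\eta^i .
\]

\emph{Step 2: proof of \eqref{variance}.} First let $\varphi$ be real-valued. Apply martingale representation on the one-player space under $P^{\bar\alpha}$, with $B^0$ included in the initial $\sigma$-field. Evaluating the result along player $i$, we obtain a bounded process
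\[
\varphi^i_t=\varphi_0(\xi^i,B^0)+\int_0^t\psi^i_s\cdot d\bar W^i_s,\qquad\varphi^i_T=\varphi(X^i),
\]
where $\int\varphi_0(\xi,B^0)\,\lambda_0(d\xi)=\langle\mu,\varphi\rangle$. Since $\bar W^i$ is a $(\G_t)$-Wiener process under $P^i$, the process $\varphi^i$ is a $P^i$-martingale. Therefore $\langle\eta^i,\varphi\rangle=\zeta^i_{S_i}\varphi^i_{S_i}$.

Under $P$ we have $d\bar W^i=dW^i-\gamma^i\,dt$, and It\^o's formula yields
\[
d(\zeta^i_t\varphi^i_t)=\zeta^i_t\,(\psi^i_t+\varphi^i_t\gamma^i_t)\cdot dW^i_t .
\]
These square-integrable martingales are driven by distinct Wiener processes, and their initial values are independent given $B^0$. So, given $B^0$, the variables $\langle\eta^i,\varphi\rangle$ are uncorrelated, and the average of their means is $\langle\mu,\varphi\rangle$. It follows that
\[
\E|\langle\wemp-\mu,\varphi\rangle|^2\le\frac1{n^2}\sum_{i=1}^n\E|\langle\eta^i,\varphi\rangle|^2 .
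\]
For Hilbert-valued $\varphi$, sum this inequality over the coordinates in an orthonormal basis. Since $\|\langle\eta^i,\varphi\rangle\|\le\zeta^i_{S_i}$, the bound \eqref{variance} follows from \eqref{secondmoment}.

\emph{Step 3: the deviation.} We claim that, for each $i$,
\begin{equation}\label{deviation}
b_i+\E\Delta(X^i)\le K'\eps+\E\langle\eta^i,\Delta\rangle .
\end{equation}
Averaging over $i$ and subtracting $\E\langle\mu,\Delta\rangle$ will then give \eqref{key}.

For the second pair of constants, $\eta^i=\zeta^i_T\delta_{X^i}$. By \eqref{cost}, the claim is then just the Nash inequality for the deviation $\bar\alpha^i$, because $e^i_t(\bar\alpha^i_t)=0$.

For the first pair, let $p=1/K\le1/2$, and drop the index $i$ from $\alpha,\bar\alpha,\gamma,\zeta,e,S$, and $W$. Player $i$ now deviates to
\[
\beta_t=(1-w_t)\alpha_t+w_t\bar\alpha_t,\qquad w_t=\frac{p\zeta_t}{1-p+p\zeta_t}.
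\]
This is a strategy, since $A$ is convex. The resulting law has density process
\[
\EE_t\Big(\int_0^\cdot w\gamma\cdot dW\Big)=1-p+p\zeta_t
\]
with respect to $P$, so it is the mixture $(1-p)P+pP^i$. The $c$-convexity of $e_t$ gives $e_t(\beta_t)\le(1-w_t)\big(e_t(\alpha_t)-\frac c2w_t|\gamma_t|^2\big)$, and therefore
\[
(1-p+p\zeta_t)\,e_t(\beta_t)\le(1-p)\Big(e_t(\alpha_t)-\frac c2w_t|\gamma_t|^2\Big).
\]
Insert this in \eqref{cost}, use the Nash inequality, and divide by $p$ to get
\begin{equation}\label{mixture}
b_i+\E\Delta(X^i)+\frac{c(1-p)}{2p}\,\E\int_0^Tw_t|\gamma_t|^2dt\le K\eps+\E[\zeta_T\Delta(X^i)] .
\end{equation}

Let $F=\{\zeta_S=K\}$. For $t\le S$ we have $w_t\ge p\zeta_t/2$. Since $u\log u-u+1\ge0$ for $u>0$, the third term on the left of \eqref{mixture} is at least
\[
\frac c8\,\E\int_0^S\zeta_t|\gamma_t|^2dt=\frac c4\,\E[\zeta_S\log\zeta_S-\zeta_S+1]\ge\frac c4K(\log K-1)P(F)=4\Lambda KP(F).
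\]
On the other hand, $\eta^i=\zeta_T\delta_{X^i}$ outside $F$, and $|\Delta|\le2\Lambda$. Hence
\[
\E[\zeta_T\Delta(X^i)]-\E\langle\eta^i,\Delta\rangle\le2\Lambda\,\E[(\zeta_T+\zeta_S)1_F]=4\Lambda KP(F).
\]
The two terms involving $P(F)$ cancel, and \eqref{deviation} follows.
\end{proof}

\subsection*{Proof of Theorem \ref{th:main}}
The second inequality in \eqref{chaos} is \eqref{entropy}. For the first, recall that $B^0$ has the same law under $P$ and $Q$, and that $Q$ is a product measure given $B^0$. The chain rule gives $H(P|Q)=\sum_iH_i$. Here $H_i$ is the expected relative entropy of the $P$-law of $X^i$ given $(B^0,X^1,\dots,X^{i-1})$, with respect to its $Q$-law given $B^0$. By the chain rule and convexity, $H(P_I|Q_I)\le\sum_{i\in I}H_i$. Now average over $I$ and use Pinsker's inequality.

For the three estimates, write
\[
\Theta=\Gamma(\emp)-\Gamma(\mu),\qquad\Xi=\langle\wemp-\mu,\phi\rangle .
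\]
By \eqref{variance}, $\E\|\Xi\|^2\le K/n$. By (M), the second term on the left of \eqref{key} is nonnegative.

\medskip\noindent\textbf{Proof of (1).} We have $|\Delta(x)-(\phi(x),\Theta)|\le2\delta$ and $\|\Theta\|\le R$. Since $\wemp$ has expected mass one,
\[
\E\langle\wemp-\mu,\Delta\rangle\le4\delta+R\,\E\|\Xi\|\le4\delta+R\sqrt{K/n}.
\]

\medskip\noindent\textbf{Proof of (2).} Let $H=H(P|Q)$, which is finite, and let $\Sigma=\|\langle\emp-\mu,\phi\rangle\|$. Under $Q$ and given $B^0$, the $X^i$ are independent and the average of their laws is $\mu$. So $\bar\Sigma:=\E^Q[\Sigma|B^0]\le n^{-1/2}$. Changing one $X^i$ changes $\Sigma$ by at most $2/n$. The bounded differences inequality \cite[Section 6.1]{BLM} then gives $\E^Qe^{t(\Sigma-\bar\Sigma)}\le e^{t^2/2n}$ for all real $t$. Integrating in $t$ against a Gaussian yields $\E^Q\exp(\frac n4(\Sigma-\bar\Sigma)^2)\le\sqrt2$. By the variational formula for entropy,
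\begin{equation}\label{transport}
\E\Sigma^2\le\frac8n\Big(H+\frac12\log2\Big)+\frac2n\le\frac{8(H+1)}n .
\end{equation}
Since $\|\Theta\|\le\ell\Sigma$, we deduce from \eqref{entropy}, \eqref{key}, and the Cauchy-Schwarz inequality that
\begin{equation}\label{closing}
cH\le n\RR\le nK'\eps+\ell\sqrt{8K(H+1)}\le nK'\eps+\frac c2(H+1)+\frac{4K\ell^2}c .
\end{equation}
This rearranges to the entropy bound. Finally, \eqref{cost} gives $|J_i(\alpha)-V_i|\le b_i+\ell\,\E\Sigma$. Average over $i$, and use \eqref{transport}, \eqref{closing}, and the entropy bound.

\medskip\noindent\textbf{Proof of (3).} By (B3) and \eqref{key},
\[
\RR+\frac1\ell\E\|\Theta\|^2\le K'\eps+\E(\Xi,\Theta)\le K'\eps+\frac\ell4\E\|\Xi\|^2+\frac1\ell\E\|\Theta\|^2 .
\]
The terms in $\Theta$ are finite and cancel. \hfill\qedsymbol

\subsection*{Proof of Theorem \ref{th:tau}}
Here $Q$ is the law of independent samples from $\mu$. From \eqref{entropy}, \eqref{key}, and $|\Delta|\le2\Lambda$, we get $H(P|Q)\le C_0n$ for some constant $C_0$. We will use the standard inequality
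\begin{equation}\label{event}
P(F)\log\frac1{Q(F)}\le H(P|Q)+\log2,
\end{equation}
valid for any event $F$.

Fix $a,r>0$. The set $\{\nu:H(\nu|\mu)\le a\}$ is $\tau$-compact \cite[Lemma 6.2.12]{dembo-zeitouni}. Cover it by finitely many basic open sets $U_1,\dots,U_m$, with points $\nu_k\in U_k$, such that $|G(\cdot,\nu)-G(\cdot,\nu_k)|\le r$ for $\nu\in U_k$. Let $F$ be the event that $\emp$ lies in none of them. Sanov's theorem in the $\tau$-topology \cite[Theorem 6.2.10]{dembo-zeitouni} gives $\limsup\frac1n\log Q(F)\le-a$. Hence $\limsup P(F)\le C_0/a$, by \eqref{event}. Now
\[
\langle\wemp-\mu,\Delta\rangle\le\sum_{k=1}^m\big|\langle\wemp-\mu,G(\cdot,\nu_k)-G(\cdot,\mu)\rangle\big|+\big(1+\langle\wemp,1\rangle\big)\big(r+2\Lambda1_F\big).
\]
By \eqref{variance}, the sum tends to $0$ in $L^2$, and $\langle\wemp,1\rangle$ tends to $1$ in $L^2$. Thus \eqref{key} and (M) give $\limsup\RR\le2r+4\Lambda C_0/a$. As $a$ and $r$ are arbitrary, $\RR\to0$, and so $H(P|Q)=o(n)$.

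Any neighborhood $U$ of $\mu$ contains a basic one, so $Q(\emp\notin U)$ is exponentially small by Hoeffding's inequality. The last claim then follows from \eqref{event}. \hfill\qedsymbol

\subsection*{Proof of Theorem \ref{th:local}}
Let $\mu=\mu^{\bar\alpha}$, and define
\[
G'(x,\nu)=\bar G(x)+G_r(x,\nu)-G_r(x,\mu).
\]
Then $\bar\alpha$ is a mean field equilibrium for $G'$. Since $|G'-G_r|\le T\omega(r)$, an $\eps$-Nash equilibrium for $G_r$ is an $(\eps+2T\omega(r))$-Nash equilibrium for $G'$.

Take $\HH=L^2([0,T]\times\T^d)$ and $N_r^2=Tr^{-d}\int\theta^2$, and set
\[
\phi(x)(t,z)=N_r^{-1}\theta_r(Y_t-z),\qquad\Gamma(\nu)(t,z)=N_rf\big(z,\theta_r*\nu_t(z)\big).
\]
This represents $G'$ with $\delta=0$. By the assumptions on $f$,
\[
(f(z,u)-f(z,u'))(u-u')\ge\ell_0^{-1}|f(z,u)-f(z,u')|^2 .
\]
Integrating this in $(t,z)$ shows that $G'$ satisfies (M), and (B3) with $\ell=\ell_0N_r^2$. Apply Theorem \ref{th:main}(3) with the second pair of constants in \eqref{constants}, which does not involve the bound on $G'$. \hfill\qedsymbol

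\section{Proofs of Theorems \ref{th:noise} and \ref{th:sunspot}}\label{se:sharp}

\subsection*{Proof of Theorem \ref{th:noise}}
\noindent\textbf{Proof of (1).} If the set of velocities has diameter $D_0$, then $A$ has diameter $D_0/\sigma_n$. We may therefore take $K'=1$ and $K=\exp(D_0^2T/\sigma_n^2)=n^{o(1)}$. Theorem \ref{th:main}(1) gives $\RR\le\eps_n+2\ell\sqrt{K/n}\to0$.

\medskip\noindent\textbf{Proof of (2).} Let $T=1024\,C$ and $u=T/8$. Players start at $0$, and their velocities lie in $[-1,1]$. Choose a smooth $\psi:\R\to[0,T]$ which vanishes on $(-\infty,5u]$ and equals $T$ on $[6u,\infty)$. Choose a smooth $\chi:\R\to[0,1]$ which equals $1$ on $(-\infty,-2u]$ and vanishes on $[-u,\infty)$. Set
\[
G(x,\nu)=-\psi(Y_T)+2T\langle\nu_T,\chi\rangle .
\]
Condition (M) holds with equality, and (B2) holds with $\phi=(1,\chi(Y_T))/\sqrt2$.

For any profile, with Wiener processes $W^j$, consider the event $\mathcal N=\{\sigma_n\max_j\sup_t|W^j_t|<u/2\}$. Its complement has probability at most
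\[
2n\exp\Big(-\frac{u^2}{8\sigma_n^2T}\Big)=2n\exp\Big(-\frac{2C}{\sigma_n^2}\Big)\le\frac2n .
\]

Consider the following profile. Everyone uses velocity $0$ until the first time that some player reaches the level $u$, and uses velocity $-1$ afterwards. On $\mathcal N$, this time never comes and all costs vanish. So $J_i\le5T/n$ for each $i$.

Now let player $i$ deviate arbitrarily, and work on $\mathcal N$. If $Y^i_T\le5u$, the realized cost of player $i$ is nonnegative. If $Y^i_T>5u$, then $Y^i$ reached the level $u$ before time $T-3u$. Every other player then ends below $-3u+u/2$. Thus the second term of $G$ is at least $2T(n-1)/n\ge T$, and the realized cost is again nonnegative. Off $\mathcal N$, the cost is at least $-T$. The profile is therefore a $(7T/n)$-Nash equilibrium, and under it $Y^i_T\to0$ in probability.

In the mean field problem, the second term of $G$ is an additive constant, which cancels in $\RR$. Without this constant, the constant velocity $1$ costs $-T/2+O(1/n)$, whereas our profile costs $O(1/n)$. Hence $\liminf\RR\ge T/2$. The same comparison shows that the mean field equilibrium has $\E^{\bar\alpha}\psi(Y_T)\ge T/2-O(1/n)$. Under it, $Y_T>5u$ therefore has probability at least $\frac12-O(1/n)$. \hfill\qedsymbol

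\subsection*{Proof of Theorem \ref{th:sunspot}}
Take $d=1$, $T=3$, $A=\R$, $L=\frac12a^2$, trivial initial states, and data that do not depend on $B^0$. We use the Gibbs principle. If $\Phi$ is a bounded function of finitely many increments of $B$, then
\[
\E^a\Big[\frac12\int a_t^2\,dt+\Phi\Big]=-\log\E^{P_0}e^{-\Phi}+H(P^a|P_\Phi),\qquad P_\Phi\propto e^{-\Phi}P_0 .
\]
Smoothing $\Phi$ shows that the last term can be made arbitrarily small with bounded feedbacks. The resulting lower bound on the cost also holds for controls adapted to a larger filtration.

Let $u\in\{-1,0,1\}$ be a function of $B_1$ which takes each value with Wiener probability $1/3$, and let $s=\operatorname{sign}(B_3-B_2)$. For a measure $\nu$, write $q=\nu(u=0)$ and $y=\langle\nu,s\rangle$. Let $y_*>0$ solve $y_*=\tanh(2y_*)$, and define $\beta$ by $e^{\beta y_*^2}=8$. Let $h$ be a Lipschitz function which equals $0$ on $[0,\frac12]$ and $2$ on $[\frac34,1]$. Set
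\[
G(x,\nu)=-\beta\big(uy+1_{\{u=0\}}y^2\big)-h(q)\,ys .
\]
This satisfies (A), and it satisfies (B2) with $\phi$ proportional to $(u,1_{\{u=0\}},s)$.

By the Gibbs principle, any mean field equilibrium has $\mu\propto e^{-G(\cdot,\mu)}P_0$. Therefore
\[
y=\tanh(h(q)y),\qquad q=\frac{e^{\beta y^2}}{e^{\beta y^2}+2\cosh\beta y}\le\frac12,
\]
where the inequality uses $|y|\le1$. Hence $h(q)=0$, so $y=0$ and $G(\cdot,\mu)=0$. The unique equilibrium is thus $\bar\alpha=0$, and $\mu$ is Wiener measure.

We now define an $n$-player profile. On $[0,1]$, each player uses a bounded feedback of that player's own path which is $1/n$-optimal for $\Phi_1=-\beta y_*^21_{\{u=0\}}$. On $[1,2]$, everyone uses the control $0$. At time $2$, let $\varsigma\in\{-1,1\}$ be the majority sign of the increments $B^j_2-B^j_1$, with ties broken in favor of $1$. On $[2,3]$, each player uses a bounded feedback of $\varsigma$ and of that player's own increments which is $1/n$-optimal for $-2y_*\varsigma s$.

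Let player $i$ use an arbitrary strategy. The variables $u^j$, $j\ne i$, are independent, and each vanishes with probability $\frac45+o(1)$. Given $\F_2$, the variables $s^j$, $j\ne i$, are independent with mean $\varsigma y_*+o(1)$. So, uniformly over the strategy of player $i$,
\[
q(\emp)\to\tfrac45,\qquad y(\emp)-\varsigma y_*\to0\qquad\text{in probability.}
\]
Also $\E[\varsigma|\F_1]=O(n^{-1/2})$, because $n-1$ of the signs defining $\varsigma$ are fair and independent given $\F_1$. The term $uy$ in $G$ therefore has vanishing mean. Consequently, again uniformly,
\[
J_i=\E\Big[\frac12\int_0^2|\alpha^i_t|^2dt+\Phi_1(X^i)\Big]+\E\Big[\frac12\int_2^3|\alpha^i_t|^2dt-2y_*\varsigma s^i\Big]+o(1).
\]
Apply the Gibbs principle to the first term, and to the second conditionally on $\F_2$. The prescribed strategy minimizes each of them to within $1/n$. The profile is thus an $o(1)$-Nash equilibrium. Along it $|y(\emp)|\to y_*>0$, whereas $y(\mu)=0$. Finally, since $H(P|Q)=O(n)$ for this profile, $s$ may be approximated by bounded continuous functions in this last limit, so $\emp$ fails to converge to $\mu$ even weakly. \hfill\qedsymbol

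\end{document}
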